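\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}^2}
\def\H{\mathcal{H}^2}
\def\E{\mathcal{E}}
\def\N{\mathcal{N}}
\def\e{\varepsilon}
\def\tr{\textup{tr}\,}
\def\dist{\textup{dist}}
\def\Int{\textup{int}\,}

\begin{document}

\title{Isoperimetric regions in three-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sets of least perimeter among the subsets of a convex body of $\R^3$ with given volume.
We prove that, for every volume, they are convex and unique up to translations.
This answers in dimension three a question of Stredulinsky and Ziemer.
A convex candidate is found as a fixed point of an implicit time-discretization scheme with obstacle.
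Its minimality is then obtained by replacing the obstacle with a penalization, and by means of a sharp
bound from below on the total mean curvature of a closed surface.
\end{abstract}

\section{Introduction}

A question of Almgren, recorded in \cite{McCann}, asks whether a drop which minimizes its surface energy
plus a convex potential energy, at fixed volume, has to be convex. Positive answers are available, under various
assumptions, in the plane and for small or large volumes, see \cite{McCann,FM,CC,DG} and references therein.
This paper deals with the case of a hard wall, in which the potential is zero in a convex container and infinite outside.

\smallskip

More precisely, given a convex body $K\subset\R^n$ and $0<m<|K|$, we look at the obstacle problem
\begin{equation}\label{iso}
\min\,\{P(F):\ F\subseteq K,\ |F|=m\},
\end{equation}
where $P$ is the full perimeter in $\R^n$. The mean curvature $\kappa$ of a solution satisfies, for some constant $\lambda>0$,
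\begin{equation}\label{formal}
\left\{\begin{array}{ll}
\kappa=\lambda & \textrm{on } \partial F\cap\Int K,\\
\kappa\le\lambda & \textrm{on } \partial F\cap\partial K.
\end{array}\right.
\end{equation}
Stredulinsky and Ziemer \cite{SZ} asked whether the solutions of \eqref{iso} are always convex. They proved it for $n=2$,
and in any dimension when a largest ball contained in $K$ touches $\partial K$ along a whole equator.
Bodies of revolution are studied in \cite{Rosales}. For a general $K$, the solutions are balls as long as a ball of volume $m$ fits in $K$,
and they are convex and unique when $m$ is at least the volume of the Cheeger set of $K$ \cite{ACC,AC}.
In the latter range they minimize $P(F)-\lambda|F|$ with no volume constraint, so that a comparison principle is at hand.
This tool is lost for intermediate volumes, where to our knowledge the question has remained open for every $n\ge3$.

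We solve the problem for $n=3$. For every convex body and every volume, the solution of \eqref{iso}
is convex and unique up to translations, and every convex set satisfying \eqref{formal} is a solution for its own volume
(Theorem \ref{thmain}). No smoothness, symmetry or strict convexity of $K$ is required.

One step of the proof relies on the work of Almeida, Chambolle and Novaga \cite{ACN} on the mean curvature flow with obstacles.
They put the constraint into each step of the implicit scheme of \cite{ATW,LS}, and they observe that it can then be traded for a forcing term.
We use the first idea to show that a minimizer of \eqref{iso} among \emph{convex} sets is a fixed point of the constrained scheme,
and hence satisfies \eqref{formal} (Theorem \ref{theq}). A penalization resembling the second one serves to compare this set with nonconvex competitors.
The forcing is now the pressure $\lambda-\kappa$ exerted by the wall on the fixed point. Seen as a measure $\eta$ on the sphere of normals,
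it leads to the unconstrained energy
\[
P(F)+\int_{\S}p_F\,d\eta-\lambda|F|,
\]
where $p_F$ is the support function of $F$. We prove that the fixed point has the lowest mountain pass level of this energy along dilations
(Theorem \ref{thpen}).

Two facts specific to dimension three enter the proof. The first one goes back to Bonnet: a surface of constant mean curvature is parallel to
one of constant Gauss curvature. This allows us to apply Minkowski's inequality to an inner parallel body.
The second one is that the total absolute mean curvature of a closed connected surface, of any genus, is at least that of the boundary of its convex hull
(Theorem \ref{thtot}). We do not know a reference for this inequality, and we prove it by counting critical points of height functions,
in the spirit of \cite{CL}.

Some further ideas are borrowed. Passing to the convex hull in order to exploit an upper bound on the mean curvature comes from
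\cite{Almgren,Kleiner,ALL}, the minimization of the maximum along rays from \cite{Nehari}, and the test function in Lemma \ref{lemconn}
from De Philippis and Goldman \cite{DG}. We point out that the method does not cover $n\ge4$, nor general convex potentials.

\section{Notation}

We work in $\R^3$, and identify sets which differ by a negligible set. We denote by $\sigma$ the surface measure on the unit sphere $\S$,
and by $B_\rho$ the closed ball of radius $\rho$ centered at the origin. A convex body is a compact convex set with nonempty interior.
If $F$ is bounded and $|F|>0$, we let $K_F$ be the smallest convex body containing almost all of $F$, and we set
$p_F(u):=\max_{x\in K_F}x\cdot u$. We recall that
\begin{equation}\label{cut}
P(F\cap K)\le P(F)\qquad\textrm{for every convex set }K.
\end{equation}

We call \emph{regular} a bounded open set $F$ of class $C^1$ whose boundary is locally the graph of a function belonging to $W^{2,q}$ for all $q<\infty$.
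Then $\nu$ is the outer normal, $A=D\nu$ the second fundamental form and $\kappa=\tr A$ the mean curvature, so that $\kappa=2$ for the unit ball.
The divergence theorem on $\partial F$ gives
\begin{equation}\label{divthm}
\int_{\partial F}\kappa\,\nu\,d\H=0,\qquad \int_{\partial F}\kappa\,x\cdot\nu\,d\H=2P(F).
\end{equation}
A bounded set $F$ is regular as soon as there are $\Lambda,r_0>0$ such that
\begin{equation}\label{almost}
P(F)\le P(F')+\Lambda|F\triangle F'|\qquad\textrm{whenever ${\rm diam}(F\triangle F')\le r_0$.}
\end{equation}
Indeed $\partial F$ is then of class $C^{1,\alpha}$ \cite[Part III]{Maggi} with bounded mean curvature, and the $W^{2,q}$ estimates for elliptic equations apply.
Where $\kappa$ is constant, $\partial F$ is analytic.

We refer to \cite{Schneider} for the following facts on convex bodies. The area measure $S_C$ of $C$ is the image of $\H|_{\partial C}$ under the Gauss map.
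It has zero barycenter, and $3|C|=\int p_C\,dS_C$. Minkowski's inequality states that
\begin{equation}\label{mink}
\int_{\S}p_{C'}\,dS_C\ \ge\ 3\,|C|^{2/3}|C'|^{1/3},
\end{equation}
with equality only if $C$ and $C'$ are homothetic. If $\partial C$ is of class $C^{1,1}$, then $\int_{\partial C}\kappa\,d\H=2\int p_C\,d\sigma$.
Functions $p$ on $\S$ are extended to $\R^3$ with degree one, and we let $r_p:=\nabla^2p+pI$, where $\nabla^2$ is the Hessian on the sphere.
If $p$ is smooth and $r_p>0$, then $u\mapsto Dp(u)$ parametrizes a convex surface with normal $u$ and second fundamental form $r_p^{-1}$.

\section{The implicit scheme}

Let $E\subseteq K$ be two convex bodies, and let $d_E$ be the signed distance from $E$, negative inside. Given $h>0$ and $s\in\R$, we consider the problem
\begin{equation}\label{step}
\min_{F\subseteq K}\ P(F)+\frac1h\int_F(d_E-s)\,dx.
\end{equation}
For $s=0$ this is one step of the scheme of \cite{ACN}. As in \cite{BCCN}, the parameter $s$ will serve to preserve the volume.

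We shall rely on the following known result. Existence and monotonicity are in \cite[Section 3]{ACN}, and convexity is proved in \cite{CC}.

\begin{theorem}\label{throf}
Let $h>0$, and let $f:\R^3\to\R$ be convex and Lipschitz, with $f(x)\to\infty$ as $|x|\to\infty$.
There is a convex function $S_hf$ such that, for every $s\in\R$, the set $\{S_hf\le s\}$ is the maximal minimizer of
$P(F)+\frac1h\int_F(f-s)\,dx$. Moreover $S_hf\le S_hf'$ if $f\le f'$.
\end{theorem}

\begin{proposition}\label{prostep}
Assume that $|E|<|K|$. If $h$ is small enough, there exists $s\in\R$ such that \eqref{step} has a convex solution with volume $|E|$.
\end{proposition}

\begin{proof}
The functions $w_j:=S_h\big(d_E+j\,\dist(\cdot,K)\big)$ are convex and increase with $j$. Let $w$ be their supremum,
and let $F_s:=\{w\le s\}$ be the intersection of the sets $F_s^j:=\{w_j\le s\}$. For all $F\subseteq K$ we have
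\[
P(F^j_s)+\frac1h\int_{F^j_s}(d_E-s)\,dx+\frac jh\int_{F^j_s}\dist(x,K)\,dx\ \le\ P(F)+\frac1h\int_F(d_E-s)\,dx.
\]
Letting $j\to\infty$ we see that $|F_s\setminus K|=0$ and that $F_s$ solves \eqref{step}.

Choose $s_0<0$ such that the convex set $Z:=\{d_E\le s_0\}$ has nonempty interior. For $h$ small, $Z$ has negative energy in \eqref{step} with $s=s_0$,
so that $|F_{s_0}|>0$. Comparing $F_{s_0}$ with $F_{s_0}\cap Z$ and using \eqref{cut} we get $|F_{s_0}\setminus Z|=0$, hence $|F_{s_0}|<|E|$.
Comparing $F_s$ with $K$ we get $|F_s|\to|K|$ as $s\to\infty$. Finally, $s\mapsto|F_s|$ is right continuous, and it is left continuous for $s>s_0$
since, $w$ being convex, the convex set $\{w<s\}$ is dense in $F_s$. Thus $|F_s|=|E|$ for some $s$.
\end{proof}

\begin{definition}\label{defeq}
A convex equilibrium in $K$ is a regular convex set $E\subseteq K$ such that, for some $\lambda>0$, we have $\kappa\le\lambda$ a.e.~on $\partial E$
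and $\kappa=\lambda$ on $\partial E\cap\Int K$.
\end{definition}

\begin{theorem}\label{theq}
For every $m\in(0,|K|)$ there exists a convex equilibrium in $K$ with volume $m$.
\end{theorem}

\begin{proof}
By Blaschke's selection theorem there is a set $E$ of least perimeter among the convex bodies of volume $m$ contained in $K$.
Let $h$, $s$ and the convex solution $F$ be given by Proposition \ref{prostep}. Since $|F|=|E|$, comparing $F$ with $E$ in \eqref{step} gives
\[
P(F)+\frac1h\int_{F\triangle E}|d_E|\,dx\ \le\ P(E)\ \le\ P(F).
\]
Hence $F=E$, that is, $E$ solves \eqref{step} among all subsets of $K$. Testing with $F'\cap K$ and recalling \eqref{cut}, we obtain \eqref{almost}
with $\Lambda=\max_K|d_E-s|/h$, so that $E$ is regular.

Let $\lambda:=s/h$. As $d_E=0$ on $\partial E$, the first variation of \eqref{step} along a smooth field $X$ is $\int_{\partial E}(\kappa-\lambda)X\cdot\nu\,d\H$.
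It is nonnegative if $X\cdot\nu<0$ on $\partial E$, and it vanishes if $X$ has compact support in $\Int K$.
This gives the two conditions on $\kappa$, and $\lambda>0$ follows from \eqref{divthm}.
\end{proof}

\section{Total mean curvature}

This section is independent of the others, and contains the main geometric estimate.

\begin{theorem}\label{thtot}
Let $\Sigma$ be a connected component of the boundary of a regular set, and let $p_\Sigma(u):=\max_{x\in\Sigma}x\cdot u$. Then
\begin{equation}\label{tot}
\int_\Sigma|\kappa|\,d\H\ \ge\ 2\int_{\S}p_\Sigma\,d\sigma.
\end{equation}
\end{theorem}

\begin{proof}
The idea is to bound $p_\Sigma$ from above by a function $\tau$ which, unlike $p_\Sigma$, has only concave kinks.\smallskip

\noindent{\it Step 1: Preliminaries.}
We can approximate $\Sigma$ in $C^1\cap W^{2,1}$ by smooth surfaces, and a smooth surface in $C^2$ by zero sets of polynomials close to its signed distance function.
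Hence we may assume that $\Sigma$ is a compact nonsingular component of an algebraic surface. We use the standard finiteness properties of semialgebraic sets \cite{BCR}.

Let $b(U)$ be the number of connected components of $U$. For a function $g$ on $\Sigma$ we set
\[
T(g):=\int_\R\big(b(\{g>t\})-\chi_{\{t<0\}}\big)\,dt .
\]
We let $f_u(x):=x\cdot u$ for $x\in\Sigma$, and $\tau(u):=T(f_u)$. The numbers $b(\{f_u>t\})$ are bounded uniformly in $u$ and $t$, and equal $1$ for $t<\min f_u$,
since $\Sigma$ is connected. Thus $\tau$ is finite and homogeneous of degree one, and
\begin{equation}\label{taup}
\tau\ge p_\Sigma .
\end{equation}
We shall repeatedly use that $b(\{g_s>0\})$ does not depend on $s$, if $g_s$ is a smooth family of functions for which $0$ is always a regular value.
By dominated convergence, this shows in particular that $\tau$ is continuous.

Let $\Omega\subseteq\S$ be the open set of those $u$ for which the critical points of $f_u$ are nondegenerate and have distinct values.
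Its complement is semialgebraic and negligible, so that it has dimension at most one.
(Sard's theorem takes care of degenerate points, and the difference of the values at two nondegenerate critical points $x\ne x'$ has gradient $x-x'$ with respect to $u$.)
Moreover $\{\det A=0\}$ has dimension at most one, so that only finitely many $u\in\S$ are such that $f_u$ has infinitely many critical points.\smallskip

\noindent{\it Step 2: The regular part.}
Near a point of $\Omega$ the critical points $x_j(u)$ of $f_u$ depend smoothly on $u$, and their number is bounded independently of $u$.
When $t$ decreases through $f_u(x_j)$, the number $b(\{f_u>t\})$ changes by a locally constant amount $\epsilon_j$.
This is $1$ at a local maximum, $-1$ at a saddle which joins two components, and $0$ otherwise. As $\sum_j\epsilon_j=1$, we get
\[
\tau(u)=\sum_j\epsilon_j\,x_j(u)\cdot u,\qquad D\tau(u)=\sum_j\epsilon_j\,x_j(u),\qquad r_\tau(u)=\sum_j\epsilon_jA_j^{-1},
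\]
where $A_j=\pm A(x_j)$ is the second fundamental form with respect to the normal $u=\pm\nu(x_j)$. If $\epsilon_j\ne0$, then $\epsilon_j$ is the sign of $\det A_j$. Hence
\[
\Delta\tau+2\tau=\sum_j\epsilon_j\frac{\tr A_j}{\det A_j}\le\sum_j\frac{(\tr A_j)^+}{|\det A_j|},
\qquad |r_\tau|\le\sum_j\frac{|A_j|}{|\det A_j|}.
\]
Applying the area formula to the two maps $\pm\nu:\Sigma\to\S$, we find that $\nabla^2\tau\in L^1(\Omega)$ and
\begin{equation}\label{regpart}
\int_\Omega(\Delta\tau+2\tau)\,d\sigma\ \le\ \int_\Sigma\big(\kappa^++(-\kappa)^+\big)\,d\H=\int_\Sigma|\kappa|\,d\H.
\end{equation}

\noindent{\it Step 3: The kinks.}
Let $u\in\S$ be such that $f:=f_u$ has finitely many critical points $x_1,\dots,x_k$. We claim that, for all $w\in\R^3$,
\begin{equation}\label{kink}
\tau(u+\e w)+\tau(u-\e w)\le2\tau(u)+o(\e)\qquad\textrm{as }\e\to0^+.
\end{equation}
Choose smooth functions $\phi_i\ge0$ on $\Sigma$ with disjoint supports, such that $\phi_i=1$ near $x_i$, and set $f^a:=f+\sum_ia_i\phi_i$ for $a\in\R^k$.
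Fix $\delta>0$ so small that the critical points of $f^a$ are exactly $x_1,\dots,x_k$ when $\max|a_i|\le\delta$,
and that distinct critical values of $f$ differ by more than $4\delta$. We first show that
\begin{equation}\label{concave}
T(f^a)+T(f^{-a})\le2T(f)\qquad\textrm{if }\max|a_i|<\delta .
\end{equation}
If $t$ has distance at least $\delta$ from the critical values of $f$, then $b(\{f^{\pm a}>t\})=b(\{f>t\})$.
Let now $c$ be a critical value and $I:=\{i: f(x_i)=c\}$. For $J\subseteq I$ define
\[
U_J:=\Big\{f+\delta\sum_{i\in J}\phi_i-\delta\sum_{i\in I\setminus J}\phi_i>c\Big\}.
\]
Let $|s|<\delta$ be different from all the $a_i$, and let $J:=\{i\in I: a_i>s\}$. Linear interpolation between the defining functions shows that
\[
b(\{f^a>c+s\})=b(U_J),\qquad b(\{f^{-a}>c-s\})=b(U_{I\setminus J}),
\]
because the values at the critical points do not cross the level. Since the $\phi_i$ have disjoint supports,
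$U_J\cap U_{I\setminus J}=U_\emptyset$ and $U_J\cup U_{I\setminus J}=U_I$. The Mayer--Vietoris sequence then gives
\[
b(U_J)+b(U_{I\setminus J})\le b(U_\emptyset)+b(U_I)=b(\{f>c+s\})+b(\{f>c-s\})\qquad(s\ne0).
\]
Integrating in $s$ and summing over $c$ we obtain \eqref{concave}. We also see that $b(\{f^a>t\})$ is bounded for a.e.~$t$, uniformly in $a$.

Take now $a_i:=\e\,x_i\cdot w$ and $g_s:=(1-s)f^a+sf_{u+\e w}$, with $s\in[0,1]$. At a critical point $y$ of $g_s$ we have $|\nabla f(y)|\le C\e$,
so that $|y-x_i|=o(1)$ for some $i$, uniformly in $s$. Since $f$ is analytic, the inequality of Bochnak and {\L}ojasiewicz \cite{BL} gives
$|f(y)-f(x_i)|\le C|y-x_i|\,|\nabla f(y)|$. Therefore
\[
g_s(y)-f(x_i)-a_i=f(y)-f(x_i)+s\e\,(y-x_i)\cdot w=o(\e).
\]
So every $t$ outside a set of measure $o(\e)$ is a regular value of all the $g_s$, and $\tau(u+\e w)=T(f^a)+o(\e)$.
In the same way $\tau(u-\e w)=T(f^{-a})+o(\e)$, and \eqref{kink} follows from \eqref{concave}.\smallskip

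\noindent{\it Step 4: Conclusion.}
Almost every great circle $\gamma$, parametrized by arclength, meets $\S\setminus\Omega$ at finitely many points, at all of which Step 3 applies,
and is such that $(\tau\circ\gamma)''=\nabla^2\tau(\gamma',\gamma')$ is integrable away from these points.
By \eqref{kink} the jumps of $(\tau\circ\gamma)'$ are nonpositive, so that by periodicity
\[
\int_{\gamma\cap\Omega}\nabla^2\tau(\gamma',\gamma')\ \ge\ 0 .
\]
Averaging over all great circles we get $\int_\Omega\Delta\tau\,d\sigma\ge0$. Together with \eqref{taup} and \eqref{regpart}, this proves \eqref{tot}.
\end{proof}

\begin{remark}\rm
Equality holds in \eqref{tot} for convex surfaces. Since the convex hull of $\Sigma$ contains a segment of length ${\rm diam}\,\Sigma$,
we also get $\int_\Sigma|\kappa|\,d\H\ge2\pi\,{\rm diam}\,\Sigma$. This is the version for the extrinsic diameter of a bound conjectured by Topping for the intrinsic one,
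see \cite{Topping,Miura}. In $\R^4$ the total mean curvature of the convex hull cannot be controlled in this way, as thin tubes around a curve show.
\end{remark}

\section{The penalized problem}

In this section we fix $\lambda>0$ and let $\rho:=1/\lambda$. We say that $\eta$ is \emph{balanced} if it is a finite nonnegative measure on $\S$, possibly zero, with $\int u\,d\eta(u)=0$.
For such $\eta$, and for a bounded set $F$ with finite perimeter and positive volume, we define
\[
L_\eta(F):=\int_{\S}p_F\,d\eta,\qquad \E_\eta(F):=P(F)+L_\eta(F)-\lambda|F|,\qquad \N_\eta(F):=\max_{t>0}\E_\eta(tF).
\]
These quantities are invariant under translations, and $L_\eta\ge0$. The function
\begin{equation}\label{cubic}
t\ \mapsto\ \E_\eta(tF)=t^2P(F)+tL_\eta(F)-\lambda t^3|F|
\end{equation}
has exactly one positive critical point, which is its maximum point on $(0,\infty)$. We denote it by $t_F$.

\subsection{Stationary sets}

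\begin{definition}\label{defstat}
A regular set $F$ is stationary if $\kappa\le\lambda$ a.e.~on $\partial F$ and $\kappa=\lambda$ on $\partial F\cap\Int K_F$.
Its pressure $\eta_F$ is the image under $\nu$ of the measure $(\lambda-\kappa)\H|_{\partial F}$.
\end{definition}

Let $F$ be stationary, and write $\eta=\eta_F$. On $\partial F\cap\partial K_F$ we have $x\cdot\nu=p_F(\nu)$. Hence \eqref{divthm} shows that $\eta$ is balanced and
\begin{equation}\label{poho}
L_\eta(F)=3\lambda|F|-2P(F),\qquad \eta(\S)=\lambda P(F)-\int_{\partial F}\kappa\,d\H .
\end{equation}
The first identity means that $t_F=1$. It follows that
\begin{equation}\label{level}
3\N_\eta(F)=3\E_\eta(F)=P(F)+2L_\eta(F)=\rho\,\eta(\S)+\rho\int_{\partial F}\kappa\,d\H+2L_\eta(F).
\end{equation}

\begin{lemma}\label{lemhull}
Let $F$ be stationary. Then:
\begin{itemize}
\item[(i)] $K_F=C_F+B_\rho$ for some convex body $C_F$;
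\item[(ii)] $\kappa\ge0$ a.e.~on $\partial F$, and $S_{C_F}\ge\rho^2\sigma+\rho\,\eta_F$, with equality if $F$ is convex;
\item[(iii)] there are smooth functions $p_j$ on $\S$, with $r_{p_j}\ge\rho I$ and $\tr r_{p_j}^{-1}\le\lambda$, which converge to $p_F$ uniformly,
and locally in $C^2$ on every open set where $p_F$ is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p$ be a smooth function touching $p_F$ from above at $u_0\in\S$. We claim that
\begin{equation}\label{visc}
r_p(u_0)\ge\rho I,\qquad \tr r_p(u_0)^{-1}\le\lambda .
\end{equation}
We have $r_p(u_0)\ge0$ since $p_F$ is convex. Adding $\e|u-u_0|^2$ to $p$, and eventually letting $\e\to0$, we may assume that $r_p(u_0)>0$.
Let $x_0\in\partial F$ be such that $x_0\cdot u_0=p_F(u_0)$. All $x\in\overline F$ satisfy $x\cdot u\le p(u)$ for $u$ near $u_0$, with equality at $(x_0,u_0)$.
Hence $x_0=Dp(u_0)$, and the surface parametrized by $Dp$ touches $F$ from outside at $x_0$.
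By the maximum principle for $W^{2,q}$ functions \cite{Bony}, its mean curvature $\tr r_p(u_0)^{-1}$ is at most $\lambda$. This gives \eqref{visc}.

A continuous function is convex if every smooth function touching it from above has nonnegative Hessian at the contact point \cite{ALL}.
By \eqref{visc}, $p_F-\rho|\cdot|$ is then convex on every plane missing the origin, and by continuity on $\R^3$.
So it is the support function of a compact convex set $C_F$, with $K_F=C_F+B_\rho$.
Moreover \eqref{visc} holds for $p_F$ at every point where it is twice differentiable, that is, almost everywhere.
This means that $\det(r_{p_F}-\rho I)\ge\rho^2$ a.e., so that $C_F$ is not contained in a plane. We have proved (i).

To get (iii), we average $p_F\circ R$ over the rotations $R$, with smooth weights concentrating at the identity.
The distributional Hessian of a convex function dominates the pointwise one, and $r\mapsto\tr r^{-1}$ is convex and decreasing on positive matrices,
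so that \eqref{visc} is inherited by the averages.

By (i), $\partial K_F$ is of class $C^{1,1}$, with principal curvatures $k_1,k_2\in[0,\lambda]$. The Lipschitz maps $x\mapsto x-\rho\nu(x)$ and $x\mapsto\nu(x)$
send $\partial K_F$ onto $\partial C_F$ and $\S$, and almost every point has only one preimage. Their Jacobians are $(1-\rho k_1)(1-\rho k_2)$ and $k_1k_2$.
By the area formula, $S_{C_F}-\rho^2\sigma$ is therefore the image under $\nu$ of
\[
\rho\,(\lambda-k_1-k_2)\,\H|_{\partial K_F}.
\]
On $\partial K_F\cap\partial F$ we have $k_1+k_2=\kappa$ a.e., since the second derivatives of two $W^{2,q}$ functions agree a.e.~where the functions do.
In particular $\kappa\ge0$, and this part of the measure gives $\rho\,\eta_F$. A point of $\partial K_F\setminus\partial F$ is not extreme,
so that one principal curvature vanishes there and $k_1+k_2\le\lambda$. This proves (ii).
\end{proof}

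\begin{proposition}\label{prolevel}
Let $E$ and $F$ be stationary sets, with $E$ convex and $\eta_F\ge\eta_E$. Assume that some connected component of $\partial F$ has convex hull $K_F$. Then
\[
\E_{\eta_F}(F)\ \ge\ \E_{\eta_E}(E),
\]
and equality holds only if $F$ is a translate of $E$.
\end{proposition}

\begin{proof}
After a translation we can assume that $0\in C_F$. Let $\mu_F:=\rho^2\sigma+\rho\,\eta_F$. By Lemma \ref{lemhull} we have $S_{C_F}\ge\mu_F\ge S_{C_E}$. Hence, by \eqref{mink},
\[
3|C_F|=\int p_{C_F}\,dS_{C_F}\ \ge\ \int p_{C_F}\,d\mu_F\ \ge\ \int p_{C_F}\,dS_{C_E}\ \ge\ 3\,|C_E|^{2/3}|C_F|^{1/3}.
\]
It follows first that $|C_F|\ge|C_E|$, and then that
\begin{equation}\label{minkuse}
\int p_{C_F}\,d\mu_F\ \ge\ 3|C_E|,
\end{equation}
with equality only if $C_F$ is a translate of $C_E$. Since $\kappa\ge0$, Theorem \ref{thtot} gives $\int_{\partial F}\kappa\,d\H\ge2\int p_F\,d\sigma$.
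Inserting this in \eqref{level} and using $p_F=p_{C_F}+\rho$, we obtain
\[
3\E_{\eta_F}(F)\ \ge\ 3\rho\,\eta_F(\S)+8\pi\rho^2+2\lambda\int p_{C_F}\,d\mu_F .
\]
For the convex set $E$ the same computation is an identity, and reads
\[
3\E_{\eta_E}(E)=3\rho\,\eta_E(\S)+8\pi\rho^2+6\lambda|C_E| .
\]
The inequality now follows from \eqref{minkuse}. In case of equality, $\eta_F=\eta_E=:\eta$ and $K_F$ is a translate of $K_E$.
Then $L_\eta(F)=L_\eta(E)$, hence $P(F)=P(E)$ by \eqref{level} and $|F|=|E|$ by \eqref{poho}. So $F$ fills $K_F$.
\end{proof}

\subsection{Minimizers}

We now show that the minimizers of $\N_\eta$ satisfy the assumptions of Proposition \ref{prolevel}.
As $\N_\eta$ is invariant under dilations, we can normalize them by requiring that $t_F=1$.

\begin{lemma}\label{lemel}
Let $\eta$ be balanced, and let $F$ be a minimizer of $\N_\eta$ with $t_F=1$. Then $F$ is stationary and $\eta_F=\eta$.
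Moreover, $F$ has least perimeter among the subsets of $K_F$ with the same volume.
\end{lemma}

\begin{proof}
For any competitor $G$ we have $\E_\eta(t_GG)=\N_\eta(G)\ge\N_\eta(F)\ge\E_\eta(t_GF)$, that is,
\begin{equation}\label{basic}
P(G)-P(F)+\frac1{t_G}\big(L_\eta(G)-L_\eta(F)\big)-\lambda t_G\big(|G|-|F|\big)\ \ge\ 0 .
\end{equation}
If $G\subseteq K_F$, then $L_\eta(G)\le L_\eta(F)$, and the last assertion follows.

Let $F\triangle F'$ have small diameter, with $P(F')\le P(F)$, and let $G:=F'\cap K_F$. Then $P(G)\le P(F')$ by \eqref{cut}, and $|G|\ge|F|/2$.
So $t_G$ is bounded by a constant depending only on $F$, $\eta$ and $\lambda$, and \eqref{basic} gives \eqref{almost}. Hence $F$ is regular.

Take now $G=({\rm id}+sX)(F)$ in \eqref{basic}, with $X$ a smooth field, and let $s\to0^+$. We have $t_G\to1$ and
\[
p_G(u)=p_F(u)+s\max_{x\in\Gamma_u}X(x)\cdot u+o(s),\qquad \Gamma_u:=\{x\in\partial F:\ x\cdot u=p_F(u)\}.
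\]
Notice that $\nu=u$ on $\Gamma_u$. By dominated convergence, and then by uniform approximation of the field $\phi\nu$, we get
\[
\int_{\partial F}(\lambda-\kappa)\,\phi\,d\H\ \le\ \int_{\S}\max_{\Gamma_u}\phi\ d\eta(u)\qquad\textrm{for all }\phi\in C(\partial F).
\]
Choosing $\phi\le0$ gives $\kappa\le\lambda$. Choosing $\phi$ with support in $\Int K_F$ gives $\kappa=\lambda$ there.
Choosing $\phi=\pm\psi\circ\nu$, with $\psi\in C(\S)$, gives $\eta_F=\eta$.
\end{proof}

\begin{lemma}\label{lemconn}
Let $F$ be as in Lemma \ref{lemel}. Then some connected component of $\partial F$ has convex hull $K_F$.
\end{lemma}

\begin{proof}
Assume by contradiction that this is false, so that $\partial F$ has at least two components. We shall find a component of $F$ which can slide in $K_F$
until it hits another one. Let $D:=\partial F\cap\Int K_F$, which is an analytic surface with $\kappa=\lambda$, and set
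\[
J\psi:=\Delta\psi+|A|^2\psi,\qquad Q(\psi):=\int_D\big(|\nabla\psi|^2-|A|^2\psi^2\big)\,d\H .
\]

\noindent{\it Step 1.}
Let $\Sigma$ be a component of $\partial F$. The open set $U:=\{u\in\S: p_\Sigma(u)<p_F(u)\}$ is not empty.
Let $u\in U$, and let $x\in\Sigma$ be such that $x\cdot u=p_\Sigma(u)$, so that $\nu(x)=\pm u$.
If $x$ belonged to $\partial K_F$ we would have $x\cdot\nu(x)=p_F(\nu(x))$. For $\nu(x)=u$ this contradicts $u\in U$,
and for $\nu(x)=-u$ it forces $\Sigma$ to lie in a plane. Thus $x\in D$, and $\kappa(x)>0$ implies $\nu(x)=u$ and $A(x)\ge0$.
By Sard's theorem, $A(x)>0$ for a.e.~$u\in U$.

Hence $D$ has two distinct components which contain a point where $A>0$. By the last assertion of Lemma \ref{lemel} and the second variation formula \cite{BdC},
$Q(\psi)\ge0$ for all $\psi\in C^\infty_c(D)$ with zero mean. So $Q$ cannot take negative values on both components.
We call $D_1$ one on which $Q(\psi)\ge0$ for all Lipschitz functions $\psi$ with compact support.\smallskip

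\noindent{\it Step 2.}
The function $\varphi:=p_F(\nu)-x\cdot\nu$ is continuous on $\partial F$, positive in $D$ and zero elsewhere. We claim that
\begin{equation}\label{linear}
\varphi=y\cdot\nu\quad\textrm{in }D_1,\qquad\textrm{for some }y\in\R^3 .
\end{equation}
Let $p_j$ be given by Lemma \ref{lemhull}, and let $\varphi_j:=p_j(\nu)-x\cdot\nu$ and $r_j:=r_{p_j}(\nu)$.
Since $\kappa$ is constant in $D$, the Codazzi equations give $J(p_j(\nu))=\tr(Ar_jA)$ and $J(x\cdot\nu)=\lambda$. Therefore
\begin{equation}\label{subsol}
J\varphi_j=\tr\big((A-r_j^{-1})\,r_j\,(A-r_j^{-1})\big)+\lambda-\tr r_j^{-1}\ \ge\ \rho\,|A-r_j^{-1}|^2 .
\end{equation}
Given $\delta>0$, for $j$ large the restriction $\psi_j$ of $(\varphi_j-\delta)^+$ to $D_1$ has compact support. From $Q(\psi_j)\ge0$ and $A\in L^2(\partial F)$ we get
\[
\int_{D_1}\psi_j\,J\varphi_j\,d\H\ \le\ \delta\int_{D_1}|A|^2\psi_j\,d\H\ \le\ C\delta .
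\]
As $\varphi>0$ in $D_1$ and $\delta$ is arbitrary, $J\varphi_j\to0$ in $L^1_{\rm loc}(D_1)$. Hence $J\varphi=0$, and $\varphi$ is analytic in $D_1$.

Near a point of $D_1$ where $A>0$ the Gauss map is a diffeomorphism, so that $p_F$ is smooth on its image.
There $r_j\to r_{p_F}(\nu)$, and \eqref{subsol} yields $r_{p_F}(\nu)=A^{-1}$. This means that $Dp_F(\nu(x))-x$ is locally equal to a constant $y$.
Taking the scalar product with $\nu$ we obtain \eqref{linear} near that point, and by analyticity in the whole of $D_1$.\smallskip

\noindent{\it Step 3.}
By \eqref{linear} we have $p_F(\nu(x))=(x+y)\cdot\nu(x)$ in $D_1$. On the dense subset where $\det A\ne0$ we can differentiate this identity with respect to $\nu$,
and we find $x+y=Dp_F(\nu(x))$. By continuity, for all $x\in D_1$ the point $x+y$ belongs to $\partial K_F$, and the normal there is $\nu(x)$.
Hence $D_1+y$ is an open subset of
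\[
\partial^+K_F:=\{z\in\partial K_F:\ y\cdot\nu_{K_F}(z)>0\}.
\]
It is also relatively closed, because $y\cdot\nu=\varphi=0$ on the relative boundary of $D_1$.
The set $\partial^+K_F$ is connected, being a graph over the interior of the projection of $K_F$ along $y$. So $D_1+y=\partial^+K_F$.

Let $F_1$ be the component of $F$ with $D_1\subseteq\partial F_1$. If $z\in\partial K_F\setminus\partial^+K_F$, then $z-y\notin\Int K_F$.
Thus $\partial(K_F-y)\cap\Int K_F=D_1$, and $F_1$ does not meet $\partial(K_F-y)$. Since $F_1$ is connected, and lies inside $K_F-y$ near $D_1$,
we have $F_1\subseteq K_F-y$. By convexity,
\[
F_1+ty\subseteq K_F\qquad\textrm{for all }t\in[0,1].
\]
Let $z$ be an extreme point of $K_F$ which maximizes $x\cdot y$. Then $z\in\overline F\setminus\overline{F_1}$ and $z\in\partial^+K_F\subseteq\overline{F_1}+y$.
So there is a first $t\in(0,1]$ for which the closures of $F_1+ty$ and $F\setminus F_1$ meet.
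The union $F'$ of these two disjoint sets satisfies $|F'|=|F|$, $P(F')\le P(F)$ and $L_\eta(F')\le L_\eta(F)$.
It is therefore a minimizer of $\N_\eta$, and it is regular by Lemma \ref{lemel}. Moreover $P(F')=P(F)$, so that the contact points belong to the support
of the perimeter measure of $F'$. But $F'$ has density one at these points, a contradiction.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thpen}
Let $E$ be a convex stationary set, and let $\eta=\eta_E$. Then
\[
\N_\eta(F)\ \ge\ \N_\eta(E)
\]
for every bounded set $F$ with finite perimeter and positive volume. Equality holds only if $F$ is homothetic to $E$.
\end{theorem}

\begin{proof}
For $\e>0$ the measure $\eta_\e:=\eta+\e\sigma$ is balanced. If $|F|=1$ we have
\[
\N_{\eta_\e}(F)\ \ge\ P(F)+\pi\e\,{\rm diam}\,K_F-\lambda .
\]
Hence, up to translations, a minimizing sequence of unit volume stays in a fixed ball and has bounded perimeter.
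The quantities $P(F)$ and $p_F(u)$ are lower semicontinuous in $L^1$, and so is $\N_{\eta_\e}$ on such sets, by \eqref{cubic} and Fatou's lemma.
Thus $\N_{\eta_\e}$ has a minimizer $F_\e$, which we dilate so that $t_{F_\e}=1$.
By Lemmas \ref{lemel} and \ref{lemconn} we can apply Proposition \ref{prolevel} to $F_\e$, and we get for all $F$
\[
\N_{\eta_\e}(F)\ \ge\ \E_{\eta_\e}(F_\e)\ \ge\ \E_\eta(E)=\N_\eta(E).
\]
The inequality follows letting $\e\to0$. If equality holds, then $t_FF$ is a normalized minimizer of $\N_\eta$.
The same two lemmas and the equality case of Proposition \ref{prolevel} show that it is a translate of $E$.
\end{proof}

\section{Convexity and uniqueness}

We finally go back to the constrained problem \eqref{iso}.

\begin{theorem}\label{thmain}
Let $K\subset\R^3$ be a convex body and let $0<m<|K|$. Then the solutions of \eqref{iso} are convex, of class $C^{1,1}$, and translates of each other.
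Moreover, every convex equilibrium in $K$ with volume $m$ is a solution.
\end{theorem}

\begin{proof}
Let $E$ be any convex equilibrium in $K$ with volume $m$; there is one by Theorem \ref{theq}. Let $\lambda$ be as in Definition \ref{defeq}.
Then $E$ is stationary, and of class $C^{1,1}$ by Lemma \ref{lemhull}. Its pressure $\eta$ is concentrated on the normals to $\partial E$ at points of $\partial K$,
and for these normals $p_E=p_K$.

Let $F\subseteq K$ satisfy $|F|=m$ and $P(F)\le P(E)$. We have
\[
L_\eta(F)\ \le\ \int_{\S}p_K\,d\eta=L_\eta(E),
\]
so that \eqref{cubic} gives $\E_\eta(tF)\le\E_\eta(tE)$ for all $t>0$. Hence $\N_\eta(F)\le\N_\eta(E)$.
By Theorem \ref{thpen}, $F$ is homothetic to $E$, and it is a translate of $E$ since the volumes are equal.
Thus $E$ solves \eqref{iso}, and every other solution is a translate of $E$.
\end{proof}

\begin{remark}\rm
Translations cannot be excluded, as the example of a small ball shows. The proof also describes the solution.
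By Lemma \ref{lemhull} it has the form $C+B_{1/\lambda}$, where $C$ solves the Minkowski problem
\[
S_C=\lambda^{-2}\sigma+\lambda^{-1}\eta .
\]
If $K$ is a polytope, $\eta$ is a sum of Dirac masses at the normals of its faces, and each mass is $\lambda$ times the area in contact with the corresponding face.
\end{remark}

\end{document}
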